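\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Berk}{\mathsf{P}}
\newcommand{\hh}{\hat{h}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Moduli spaces of maps with a periodic critical point: rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

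\begin{abstract}
The curve $\Per_n(0)$ of quadratic rational maps with a critical point of period $n$ is expected to have no points over a given number field once $n$ is large. We deduce this from the $abc$ conjecture with an arbitrary exponent. The same hypothesis bounds the length of a finite rational critical orbit for all rational maps of any given degree, and gives Silverman's conjectural lower bound for the canonical height of a critical point. Behind these implications is an unconditional theorem: if a map has a long rational critical orbit of small height, then the product of its bad primes is at most a small power of its height. For bicritical maps of odd degree $d$ we need no hypothesis. We show that the corresponding curve $\Per_{d,n}$ has no $\QQ$-rational point unless $n$ divides $24$.
\end{abstract}
\maketitle

\section{Introduction}

Milnor's curve $\Per_n(0)$ \cite{Milnor} consists of the conjugacy classes of quadratic rational maps that have a critical point of exact period $n$. It is defined over $\QQ$, and is a dynamical counterpart of the modular curve $Y_1(n)$. The Uniform Boundedness Conjecture \cite{MS} predicts a counterpart of the theorems of Mazur and Merel: if $K$ is a number field, then $\Per_n(0)(K)$ should be empty for all large $n$. There is no local obstruction. Indeed, Ramadas \cite{Ramadas} found a smooth $\QQ$-rational point on a completion of $\Per_n(0)$ for every $n\ge4$, so these curves have points over $\RR$ and over every $\QQ_p$.

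For elliptic curves, Frey \cite{Frey} and Hindry--Silverman \cite{HS} showed that Szpiro's conjecture implies both uniform boundedness of torsion and Lang's lower bound for the canonical height. We prove the analogous implication for critical points of arbitrary rational maps.

For a finite place $v$ of $K$ with residue field of size $q_v$, put $\ell_v=(\log q_v)/[K:\QQ]$. For $\lambda\in K\setminus\{0,1\}$, let $h(\lambda)$ be the absolute logarithmic height, and let $\rad(\lambda)$ be the sum of $\ell_v$ over the places at which $\lambda$ reduces to $0$, $1$ or $\infty$. The \emph{weak $abc$ conjecture for $K$} asserts that there is some constant $C_K\ge1$ with
\begin{equation}\label{eq:abc}
h(\lambda)\le C_K\,(1+\rad(\lambda))\qquad\text{for all }\lambda\in K\setminus\{0,1\}.
\end{equation}
Over $\QQ$, it says that if $a+b=c$ are coprime positive integers, then $c$ is at most a fixed power of the radical of $abc$. This follows from Szpiro's conjecture with any exponent. Below, $\hh_f$ is the canonical height of $f$, and $h_{\cM_d}$ is the height attached to a fixed projective embedding of the moduli space $\cM_d$ of degree-$d$ maps.

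\begin{theorem}\label{thm:main}
Fix $d\ge2$ and a number field $K$ for which the weak $abc$ conjecture holds. There are constants $B$ and $\delta>0$ such that, for every $f\in K(z)$ of degree $d$ and every critical point $c\in\PP^1(K)$ of $f$, either the orbit of $c$ has at most $B$ points, or
\[
\hh_f(c)\ge\delta\max\{1,h_{\cM_d}(f)\}.
\]
\end{theorem}

\begin{cor}\label{cor:pern}
If the weak $abc$ conjecture holds for $K$, then $\Per_n(0)(K)$ is empty for all large $n$.
\end{cor}

A rational map is \emph{bicritical} if it has exactly two critical points. Ramadas--Silversmith \cite{RS} study the curve $\Per_{d,n}$ of degree-$d$ bicritical maps with a marked critical point of period $n$, which for $d=2$ is birational to $\Per_n(0)$. In odd degree we obtain unconditional results, and they apply to all rational preperiodic points.

\begin{theorem}\label{thm:odd}
Let $d\ge3$ be odd.
\begin{enumerate}
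\item Let $f\in\QQ(z)$ be a bicritical map of degree $d$ whose critical points are rational. Then $f$ has at most $192$ preperiodic points in $\PP^1(\QQ)$, and each of them is periodic of period dividing $24$. In particular, $\Per_{d,n}(\QQ)$ is empty unless $n$ divides $24$.
\item Suppose that every prime factor of $d$ exceeds $2D+1$. If $[K:\QQ]\le D$ and $f\in K(z)$ is bicritical of degree $d$, then the number of preperiodic points of $f$ in $\PP^1(K)$ is bounded in terms of $d$ and $D$.
\end{enumerate}
\end{theorem}

We prove Theorem \ref{thm:main} by extracting a counterexample to \eqref{eq:abc} from a long critical orbit. Call a map $f$ \emph{normalized} if $0$ is a critical point, $f(0)=1$ and $f(1)=\infty$, and write $x_i=f^i(0)$. If a $K$-rational critical point has at least three points in its orbit, then a unique change of coordinates, defined over $K$, puts it in this position. A normalized map of degree $d$ is \emph{degenerate} at a discrete valuation if it has bad reduction in the given coordinate, or if two of $x_0,\ldots,x_{2d+1}$ have the same reduction. Let $h(f)$ be the height of the coefficient vector of $f$ in $\PP^{2d+1}$. The following theorem is unconditional.

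\begin{theorem}\label{thm:radical}
For every $d\ge2$ and $\varepsilon>0$, there are $N\ge2d+2$ and $\kappa>0$ with the following property. Let $K$ be any number field, and let $f\in K(z)$ be normalized of degree $d$. If $x_0,\ldots,x_{N-1}$ are distinct and $\hh_f(0)\le\kappa(1+h(f))$, then
\[
\sum_{v\,:\,f\text{ is degenerate at }v}\ell_v\ \le\ \varepsilon\,(1+h(f)).
\]
\end{theorem}

Thus each of $x_3,\ldots,x_{2d+1}$ has small radical. These points determine $f$, so one of them has height comparable to $h(f)$. Inequality \eqref{eq:abc} then bounds $h(f)$, which leaves finitely many maps.

\subsection{Finding \texorpdfstring{$abc$}{abc} triples in a critical orbit}
At a finite place $v$, the points of $\PP^1(K_v)$ span a tree in the Berkovich line, and the branch points of this tree are at integer distances from one another. A large set of points of small height is nearly equidistributed on the Julia set at most places, so at those places the Julia set must nearly fit inside the tree. For a general orbit this is no restriction. For example, if $p$ is an odd prime, then the whole $p$-adic Julia set of $z^2-p^{-2}$ lies in $\QQ_p$.

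A critical orbit behaves differently. Consider a shortest edge of the tree spanned by the Julia set. If the critical orbit crosses this edge infinitely often, then the edge has iterated preimages arbitrarily close to the critical point. There, pulling back divides lengths by at least $2$, and we obtain a shorter edge. So a rational critical orbit over a discretely valued field never fills out a Julia set having more than one point (Lemma \ref{lem:onepoint}). A compactness argument makes this uniform over the primes that divide the resultant to bounded order. Such primes therefore contribute little, and the remaining bad primes occur to high powers.

\begin{rem}
The weak $abc$ conjecture is open; see \cite{Pasten} for what is known. We have not been able to remove it from Corollary \ref{cor:pern}. Theorem \ref{thm:main} concerns critical points only, and because of the compactness argument we obtain no explicit values for its constants.
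\end{rem}

\subsection{Notes and references}
It was shown in \cite{RS} that $\Per_5(0)(\QQ)$ is empty. Looper deduced uniform boundedness for $z^d+c$, $d\ge5$, from the $abc$ conjecture \cite{Looper1}, and for all polynomials from a higher-dimensional conjecture of Vojta type \cite{Looper2}. Zhang \cite{Zhang} recently proved it unconditionally for $z^d+c$ over any fixed number field when $d\ge4$, and over fields not containing $\sqrt{-3}$ when $d=3$. His introduction also surveys the bounds that depend on the number of bad primes. For one-parameter families over complex function fields, see Ji--Xie \cite{JX}. The height inequality in Theorem \ref{thm:main} is predicted, for all non-preperiodic rational points, by Silverman \cite[Conjecture 4.98]{Silverman}. Ingram \cite{Ingram} proved unconditionally that, away from the flexible Latt\`es maps, the \emph{sum} of the canonical heights of all critical points is comparable to $h_{\cM_d}$.

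The closest earlier work is Looper's paper \cite{Looper3}. She considers polynomials of degree $d\ge3$ with a finite superattracting point of \emph{fixed} period $m$. Assuming $abc$, she bounds the number of all their $K$-rational preperiodic points in terms of $K$, $d$ and $m$, and proves a height bound with the same dependence. The plan of using equidistribution to force large exponents at the bad primes, and then applying $abc$, is taken from that paper and from \cite{HS}. Her large exponents come from the shape of the Julia set next to the superattracting basin. Here the period is the quantity to be bounded and the map need not be a polynomial, and we use the shortest-edge argument instead. The link between recurrent critical points and ramification in non-archimedean Julia sets appears in work of Kiwi \cite{Kiwi} and Trucco \cite{Trucco} on polynomials. Ultrafilter limits of rational maps were used by Luo \cite{Luo} and Favre--Gong \cite{FG}.

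Theorem \ref{thm:odd} uses places at which there are no nontrivial $d$-th roots of unity, as Zhang does for $z^3+c$. Its proof extends to trees the analysis of periods at primes of good reduction in \cite[Theorem 2.21]{Silverman}.

\section{Background: heights, trees and Green's functions}

Throughout, $d\ge2$ is fixed, and $C,C_0,C_1,C_2$ are positive constants depending only on $d$. The value of $C$ may change from line to line. In any characteristic, a critical point is a point of local degree at least $2$.

\subsection{Heights}
A \emph{lift} of $f$ is a pair $F=(F_0,F_1)$ of coprime binary forms of degree $d$ with $f(z)=F_0(z,1)/F_1(z,1)$. For vectors $X,Y$ in the plane, $X\wedge Y$ denotes their determinant.

\begin{lemma}\label{lem:height}
Let $f\in K(z)$ be normalized of degree $d$, with $x_0,\ldots,x_{2d+1}$ distinct. Then some $\lambda\in\{x_3,\ldots,x_{2d+1}\}$ satisfies $1+h(f)\le C_2(1+h(\lambda))$.
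\end{lemma}
\begin{proof}
Choose homogeneous coordinates $X_i$ for $x_i$. The conditions $F(X_i)\wedge X_{i+1}=0$, for $0\le i\le2d$, are $2d+1$ linear equations in the $2d+2$ coefficients of a lift $F$. If $F'$ is any solution, then $F\wedge F'$ is a form of degree $2d$ with $2d+1$ distinct zeros. It therefore vanishes, and $F'$ is a scalar multiple of $F$. So the coefficients of $F$ are proportional to the signed maximal minors of the system. These are multihomogeneous polynomials in the $X_i$ that depend only on $d$. Hence $h(f)\le C(1+\sum_i h(x_i))$.
\end{proof}

\subsection{The Berkovich line}\label{sec:berk}
Let $k$ be a complete discretely valued field. Here and in Sections \ref{sec:local} and \ref{sec:odd}, we scale the absolute value so that $-\log|\cdot|=\ord$ has value group $\ZZ$ on $k^\times$. Let $\Berk$ be the Berkovich projective line over a completed algebraic closure of $k$, and let $\HH\subset\Berk$ be the set of non-classical points. We write $\zeta(a,t)$ for the point given by the closed disc of center $a$ and radius $t$. We use the following standard facts, for which see \cite[Chapters 2, 9, 10]{BR} or \cite[Chapters 6--8]{Benedetto}.

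\begin{enumerate}[label=(B\arabic*)]
\item\label{B:tree} Any two points of $\Berk$ are joined by a unique segment. The space $\HH$ carries a path metric in which $[\zeta(a,t),\zeta(a,t')]$ has length $|\log(t/t')|$. The \emph{directions} at $y$ are the components of $\Berk\setminus\{y\}$, and they are open. Type III points are dense in every nontrivial segment, and have exactly two directions.
\item\label{B:map} A nonconstant rational function $\psi$ acts continuously on $\Berk$ and preserves types. The local degrees $\deg_y\psi$ multiply under composition and sum to $\deg\psi$ over each fiber. A segment in $\HH$ can be cut into finitely many pieces, on the interior of each of which $\psi$ is injective, has constant local degree, and multiplies lengths by that degree.
\item\label{B:directions} Taking images of short initial segments defines a surjection $\psi_*$ from the directions at $y$ to the directions at $\psi(y)$, and $\psi(U)\supseteq\psi_*U$ for every direction $U$. At a fixed point $y$ of type II, $\psi_*$ is a rational map of degree $\deg_y\psi$ over the algebraic closure of the residue field.
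\item\label{B:julia} The Julia set $J\subset\Berk$ of a map $f$ of degree $d$ is nonempty and satisfies $f^{-1}(J)=J$. Either it is a single type II point, or it has no isolated points. It equals $\{\zeta(0,1)\}$ if and only if $f$ has good reduction.
\end{enumerate}

A \emph{$k$-vertex} is a point $\zeta(a,|b|)$ with $a\in k$ and $b\in k^\times$. Equivalently, it is a point at which three different directions meet $\PP^1(k)$. The distance between two $k$-vertices is an integer.

\begin{lemma}\label{lem:closure}
A point of $\HH$ in the closure of $\PP^1(k)$ is a $k$-vertex.
\end{lemma}
\begin{proof}
Let $y$ be such a point. For $a\in k$, the value of $|z-a|$ at $y$ lies in $|k^\times|$ by continuity. These values are bounded away from $0$ because $y\in\HH$, so their infimum is attained. After an affine change of coordinates over $k$, it equals $1$ and is attained at $a=0$. Then $y$ lies in the closed unit disc, but in no residue class that contains a point of $k$. The other residue classes are open and miss $\PP^1(k)$. So $y=\zeta(0,1)$.
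\end{proof}

\subsection{Green's functions}
Let $f$ be a map of degree $d$ over a complete valued field, now possibly archimedean, and let $F$ be a lift. We write $\|\cdot\|$ for the largest absolute value of a coordinate or coefficient, and put
\[
r(f)=\log\frac{\|F\|^{2d}}{|\Res F|}.
\]
In the non-archimedean case, $r(f)\ge0$, with equality exactly for good reduction, and we put $s(f)=r(f)$. In the archimedean case, $r(f)\ge-C$, and we put $s(f)=|r(f)|+1$.

If $\|F\|=1$, the usual resultant identities give $\bigl|\log\|F(X)\|-d\log\|X\|\bigr|\le Cs(f)$. The escape rate $G(X)=\lim d^{-m}\log\|F^m(X)\|$ then satisfies
\begin{equation}\label{eq:escape}
\bigl|\log\|F^m(X)\|-d^mG(X)\bigr|\le Cs(f)\qquad\text{for all }m\ge0.
\end{equation}
The \emph{Arakelov--Green function} of $f$ is
\[
g(x,y)=-\log|X\wedge Y|+G(X)+G(Y)-\frac{\log|\Res F|}{d(d-1)},
\]
where $X,Y$ are homogeneous coordinates of $x,y$. It is independent of the choices of $F$, $X$ and $Y$, and equals $+\infty$ when $x=y$. We need the local step in the equidistribution theorem for small points, which is a consequence of the energy minimization principle.

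\begin{theorem}[{Baker--Rumely \cite[Theorem 8.53 and \S\S10.2--10.3]{BR}; see also \cite{FRL}}]\label{thm:equi}
Suppose that the field is non-archimedean and nontrivially valued. Let $S_j$ be finite sets of classical points such that $|S_j|\to\infty$ and
\[
\limsup_{j\to\infty}\ |S_j|^{-2}\sum_{x,y\in S_j,\ x\ne y}g(x,y)\le0.
\]
Then the uniform probability measures on the $S_j$ converge weakly to the canonical measure of $f$, whose support is $J$.
\end{theorem}

For a normalized map $f$ and $m\ge1$, define the \emph{energy}
\[
E_m(f)=d^{-2m}\sum_{0\le i,j<d^m,\ i\ne j}g(x_i,x_j)\ \in\ \RR\cup\{+\infty\}.
\]
The next lemma is Baker's inequality \cite{Baker}. We include his argument in order to record how the constant depends on $f$.

\begin{lemma}\label{lem:baker}
We have $E_m(f)\ge-C_1\,s(f)\,m\,d^{-m}$.
\end{lemma}
\begin{proof}
Put $M=d^m$, and assume that $\|F\|=1$ and that $x_0,\ldots,x_{M-1}$ are distinct. Write $F^j=(F^{(j)}_0,F^{(j)}_1)$, and consider the $M$ forms
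\[
P_a=\prod_{j=0}^{m-1}\bigl(F_0^{(j)}\bigr)^{a_j}\bigl(F_1^{(j)}\bigr)^{d-1-a_j},\qquad a\in\{0,\ldots,d-1\}^m,
\]
of degree $M-1$. A relation $\sum_{i=0}^{n}A_iF_0^iF_1^{n-i}=0$ with forms $A_i$ of degree $d-1$ is trivial, because $F_0$ would divide the first nonzero $A_i$. By induction on $m$, the $P_a$ are therefore a basis of the forms of degree $M-1$. This holds over any field as long as $\Res F\ne0$. Since the resultant is an irreducible integer polynomial, the determinant of the $P_a$ in the monomial basis is $\pm(\Res F)^b$ for some $b$. Comparing degrees in the coefficients of $F$ gives $2db=M\bigl(\frac{M-1}{d-1}-m\bigr)$.

By \eqref{eq:escape}, $\log|P_a(X)|\le(M-1)G(X)+Cms(f)$. Let $X_i$ be homogeneous coordinates of $x_i$. The Vandermonde identity gives
\[
b\log|\Res F|+\sum_{i<j}\log|X_i\wedge X_j|=\log\bigl|\det\bigl(P_a(X_i)\bigr)\bigr|\le(M-1)\sum_iG(X_i)+CmMs(f).
\]
In the archimedean case, the last term absorbs $\log M!$. Doubling and rearranging, we obtain
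\[
M^2E_m(f)\ge-2CmMs(f)-\frac{mM}{d}\log|\Res F|,
\]
and $\log|\Res F|\le s(f)$.
\end{proof}

Finally, let $f$ be defined over a number field $K$. At each place $v$, use the absolute value that extends the usual one on $\QQ$, write $g_v$, $r_v$, $s_v$, $E_{m,v}$ for the quantities above, and put $n_v=[K_v:\QQ_v]/[K:\QQ]$. The product formula gives $\sum_vn_vr_v=2d\,h(f)$. It also gives, for distinct $x,y\in\PP^1(K)$,
\begin{equation}\label{eq:global}
\sum_vn_v\,g_v(x,y)=\hh_f(x)+\hh_f(y)\qquad\text{and}\qquad\sum_vn_vs_v\le C_0(1+h(f)).
\end{equation}

\section{The critical orbit at one prime}\label{sec:local}

Let $k$ be a complete discretely valued field, with no restriction on its characteristic or its residue field. Let $f\in k(z)$ be normalized of degree $d$, with Julia set $J$. We say that the critical orbit \emph{fills} $J$ if every open subset of $\Berk$ that meets $J$ contains $x_m$ for infinitely many $m$.

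Let $\Gamma$ be the set of points $y\in\HH$ such that either $y\in J$, or at least three directions at $y$ meet $J$. An \emph{edge} is an open segment $e=(a,b)$ that joins two distinct points of $\Gamma$ and is disjoint from $\Gamma$. We write $A_e$ for the component of $\Berk\setminus\{a,b\}$ containing $e$.

\begin{lemma}\label{lem:edges}
Suppose that the critical orbit fills $J$, and that $J$ is not a single point.
\begin{enumerate}
\item\label{it:vertices} $\Gamma$ consists of $k$-vertices, and $f^{-1}(\Gamma)\subseteq\Gamma$.
\item\label{it:onedge} Each $A_e$ is disjoint from $\Gamma$. A type III point lies on an edge if and only if both of its directions meet $J$.
\item\label{it:pullback} Let $y$ be a type III point on an edge $e$, and let $f^m(y')=y$. Then $y'$ lies on an edge $e'$, and $f^m$ maps $e'$ injectively into $e$, multiplying lengths by $\deg_{y'}f^m$.
\end{enumerate}
\end{lemma}
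\begin{proof}
(1) Points of $J\cap\HH$ are $k$-vertices by Lemma \ref{lem:closure}. A direction that meets $J$ contains some $x_m\in\PP^1(k)$, so the other points of $\Gamma$ are $k$-vertices too. Next, let $U$ be a direction at a point $y'$. If $f_*U$ meets $J$, then so does $U$, by \ref{B:directions} and \ref{B:julia}. Since $f_*$ is surjective,
\begin{equation}\label{eq:valence}
\text{at least as many directions meet $J$ at $y'$ as at $f(y')$.}
\end{equation}
Together with $f^{-1}(J)=J$, this gives $f^{-1}(\Gamma)\subseteq\Gamma$.

(2) Observe that a direction containing a point of $\Gamma$ always meets $J$. So at a point of an edge $e$, the two directions along $e$ meet $J$. No third direction there can meet $\Gamma$, because $e$ is disjoint from $\Gamma$. This proves the first statement and the ``only if'' part of the second.

Conversely, suppose that both directions at a type III point $y$ meet $J$, and let $U$ be one of them. Since $J$ has no isolated points, $U$ contains distinct points $z,z'\in J$. Let $w\in U$ be the point at which the segments $[y,z]$ and $[y,z']$ separate. Either $w$ is one of $z,z'$ and lies in $J\cap\HH$, or three directions at $w$ meet $J$. In both cases $w\in\Gamma$. Thus $y$ lies on a segment between two points of $\Gamma$. By (1), this segment contains only finitely many points of $\Gamma$, and $y$ is not one of them. So $y$ lies on an edge.

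(3) By (2) and \eqref{eq:valence}, $y'$ lies on an edge $e'$. The set $f^m(A_{e'})$ is connected, contains $y$, and misses $\Gamma$ by (1) and (2). Hence it is contained in $A_e$. Choose coordinates on the source and target in which $A_{e'}=\{t'<|z|<1\}$ and $A_e=\{t<|z|<1\}$. Then $f^m$ has no zeros or poles on $A_{e'}$, so
\[
f^m(z)=\alpha z^j(1+\eta(z)),\qquad j\in\ZZ,\quad|\eta|<1\text{ on }A_{e'}.
\]
If $j=0$, the image of $A_{e'}$ lies in the disc $|z-\alpha|<|\alpha|$, which misses $e$. So $j\ne0$, and $f^m$ sends $\zeta(0,u)\in e'$ to $\zeta(0,|\alpha|u^j)\in e$ with local degree $|j|$.
\end{proof}

\begin{lemma}\label{lem:onepoint}
If the critical orbit fills $J$, then $J$ is a single point.
\end{lemma}
\begin{proof}
Suppose not. By Lemma \ref{lem:edges}, edges exist and their lengths are positive integers. Choose a shortest edge $e$ and a type III point $y\in e$. By minimality and Lemma \ref{lem:edges}\eqref{it:pullback}, whenever $f^m(y')=y$,
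\begin{equation}\label{eq:unramified}
\deg_{y'}f^m=1,\quad\text{and $f^m$ maps the edge through $y'$ isometrically onto $e$.}
\end{equation}
In particular, $y$ has $d\ge2$ distinct preimages, each on a shortest edge. At most one of them is periodic. Replacing $y$ by another, we may assume that $y$ is not periodic. The sets $Y_m=f^{-m}(y)$, for $m\ge1$, are then pairwise disjoint. Let $Y$ be their union.

We claim that the segment $I=[x_0,x_1]$ meets $Y$ in a finite set. Near $x_0=0$ we have $f(z)=1+\alpha z^j+\cdots$, with $\alpha\ne0$ and $j\ge2$. For small $u>0$, it follows that $f$ sends $\zeta(0,u)$ to $\zeta(1,|\alpha|u^j)$ with local degree $j$. By \eqref{eq:unramified}, neither of these two points lies in $Y$. So $I\cap Y$ is contained in a subsegment of finite length. This subsegment contains finitely many points of $\Gamma$, so it meets finitely many components of $\Berk\setminus\Gamma$, and hence finitely many edges. By \eqref{eq:unramified}, each point of $Y$ lies on an edge, and divides it into the same two lengths as $y$ divides $e$. An edge has at most two such points. This proves the claim.

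Since the $Y_m$ are disjoint, $I$ misses $Y_m$ for all large $m$. For such $m$, the connected set $f^m(I)$ misses $y$ and contains both $x_m$ and $x_{m+1}$. So the critical orbit eventually stays in one of the two directions at $y$. The other direction is open and meets $J$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:good}
If the critical orbit fills $J$, then $f$ has good reduction, and the points $x_0,x_1,x_2,\ldots$ have pairwise distinct reductions.
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:onepoint} and \ref{lem:closure}, $J$ is a single $k$-vertex $\xi$. As $f^{-1}(\xi)=\{\xi\}$, the map $f$ sends each direction at $\xi$ into a direction at $\xi$. If $x_i$ and $x_j$ lay in the same direction for some $i\ne j$, the whole orbit would lie in finitely many directions. The valuation is discrete, so the $k$-points in one direction lie in a closed disc not containing $\xi$. The orbit would then avoid a neighborhood of $\xi$, contrary to hypothesis. So the $x_i$ lie in pairwise distinct directions at $\xi$. Since $0$, $1$ and $\infty$ are among them, $\xi=\zeta(0,1)$, and both assertions follow.
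\end{proof}

We now make this uniform in $k$ and $f$.

\begin{lemma}\label{lem:uniform}
Fix $R>0$ and a sequence of positive integers $m_1<m_2<\cdots$. There is an integer $t$, depending only on these data and on $d$, with the following property. If $f$ is a degenerate normalized map of degree $d$ over a complete discretely valued field, and $r(f)\le R$, then $E_{m_j}(f)\ge1/j$ for some $j\le t$.
\end{lemma}
\begin{proof}
Otherwise, for each $t$ there is a degenerate normalized map $f_t$, over a field with valuation ring $O_t$, such that $r(f_t)\le R$ and $E_{m_j}(f_t)<1/j$ for all $j\le t$. Choose lifts $\Phi_t$ with $\|\Phi_t\|=1$.

Take limits in $t$ along a fixed non-principal ultrafilter. For $a=(a_t)\in\prod_tO_t$, put $\ord(a)=\lim\ord(a_t)\in\ZZ_{\ge0}\cup\{\infty\}$. The elements with $\ord(a)=\infty$ form a prime ideal, and $\ord$ induces a valuation with value group $\ZZ$ on the fraction field of the quotient. Let $k$ be the completion of this field. The sequence $(\Phi_t)$ defines a pair of forms $F$ over $k$, with $\|F\|=1$ and $\ord\Res F=\lim r(f_t)\le R$. So $F$ is a lift of a map $f\in k(z)$ of degree $d$. Being normalized means that $z^2$ divides $F_0(z,1)-F_1(z,1)$ and that $F_1(1,1)=0$. These linear conditions pass to the limit, so $f$ is normalized.

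Put $X_i=F^i(0,1)$ and $X_{i,t}=\Phi_t^i(0,1)$. The coordinates of these vectors are given by universal integer polynomials in the coefficients, so
\[
\|X_i\|=\lim\|X_{i,t}\|\qquad\text{and}\qquad\ord(X_i\wedge X_j)=\lim\ord(X_{i,t}\wedge X_{j,t}).
\]
By \eqref{eq:escape}, the escape rate of $X_{i,t}$ under $\Phi_t$ is within $CRd^{-m}$ of $d^{-m}\log\|X_{i+m,t}\|$ for every $m$, and the same is true for $F$. Hence these escape rates converge to $G(X_i)$. It follows that $E_m(f)=\lim E_m(f_t)$ for every $m$, and so $E_{m_j}(f)\le1/j$ for every $j$.

In particular, the points $f^i(0)$ are distinct. By Theorem \ref{thm:equi}, applied to the first $d^{m_j}$ of them, the critical orbit of $f$ fills its Julia set. Lemma \ref{lem:good} now gives $\ord\Res F=0$, and $\ord(X_i\wedge X_j)=0$ for $0\le i<j\le2d+1$. These are finitely many limits of integers, so the same equalities hold for some $\Phi_t$. Then $f_t$ is not degenerate, a contradiction.
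\end{proof}

\section{The \texorpdfstring{$abc$}{abc} triple}

We sum the estimates of Section \ref{sec:local} over the places of a number field.

\begin{proof}[Proof of Theorem \ref{thm:radical}]
Put $R=3C_0/\varepsilon$, and choose $m_1<m_2<\cdots$ growing so quickly that
\[
C_0C_1\sum_{j\ge1}j\,m_j\,d^{-m_j}\le\varepsilon/3.
\]
Let $t$ be given by Lemma \ref{lem:uniform}, and put $N=\max\{d^{m_t},2d+2\}$ and $\kappa=\varepsilon/(6t^2d^N)$. None of these choices involves $K$.

Let $f$ satisfy the hypotheses of the theorem, and write $H=1+h(f)$. Suppose that $d^m\le N$. Since $\hh_f(x_i)=d^i\hh_f(0)$, the first formula in \eqref{eq:global} gives $\sum_vn_vE_{m,v}\le2d^N\kappa H$. Lemma \ref{lem:baker} gives $\max\{E_{m,v},0\}\le E_{m,v}+C_1s_vmd^{-m}$. Therefore
\begin{equation}\label{eq:positive}
\sum_vn_v\max\{E_{m,v},0\}\le\bigl(2d^N\kappa+C_0C_1\,m\,d^{-m}\bigr)H.
\end{equation}

Let $v$ be a finite place at which $f$ is degenerate. When the absolute value on $K_v$ is rescaled as in Section \ref{sec:berk}, the quantities $r(f)$ and $E_m(f)$ become $n_vr_v/\ell_v$ and $n_vE_{m,v}/\ell_v$. By Lemma \ref{lem:uniform}, either the first exceeds $R$, or $n_vE_{m_j,v}/\ell_v\ge1/j$ for some $j\le t$. In both cases,
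\[
\ell_v\le\frac{n_vs_v}{R}+\sum_{j=1}^tj\,n_v\max\{E_{m_j,v},0\}.
\]
Summing over these places, and using \eqref{eq:global} and \eqref{eq:positive}, we obtain
\[
\sum_v\ell_v\le\Bigl(\frac{C_0}{R}+2t^2d^N\kappa+C_0C_1\sum_{j=1}^tj\,m_j\,d^{-m_j}\Bigr)H\le\varepsilon H.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that the orbit of $c$ has at least three points, and hence that $f$ is normalized and $c=0$. Put $H=1+h(f)$. The quotient map from the space of degree-$d$ maps to $\cM_d$ is a morphism, so $\max\{1,h_{\cM_d}(f)\}$ is at most a constant multiple of $H$.

Take $N$ and $\kappa$ from Theorem \ref{thm:radical}, with $\varepsilon=1/(2C_2C_K)$. There is nothing more to prove if the orbit has fewer than $N$ points, or if $\hh_f(0)>\kappa H$. In the remaining case, let $\lambda$ be given by Lemma \ref{lem:height}. Since $(x_0,x_1,x_2)=(0,1,\infty)$, the map $f$ is degenerate at every place counted by $\rad(\lambda)$. So $\rad(\lambda)\le\varepsilon H$, and \eqref{eq:abc} gives
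\[
H\le C_2(1+h(\lambda))\le C_2(1+C_K)+H/2.
\]
By Northcott's theorem, only finitely many $f\in K(z)$ satisfy this bound. For each of them, either $0$ has a finite orbit or $\hh_f(0)>0$. We account for these maps by increasing $B$ and decreasing $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pern}]
Let $n\ge3$. A point of $\Per_n(0)(K)$ is a conjugacy class of quadratic maps over $\overline K$ that is stable under $\operatorname{Gal}(\overline K/K)$. Post-critically finite classes have bounded height in $\cM_2$ \cite[Theorem 1.1]{BIJL}, so only finitely many lie in $\cM_2(K)$, and they account for finitely many $n$. In any other class, exactly one critical point is periodic. The class then contains a unique normalized map for which $0$ is periodic. By uniqueness this map is defined over $K$, and Theorem \ref{thm:main} gives $n\le B$.
\end{proof}

\section{Bicritical maps of odd degree}\label{sec:odd}

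Let $k$ be a finite extension of $\QQ_p$, with residue field of size $q$, that contains no $d$-th root of unity other than $1$. Let $f\in k(z)$ be bicritical of degree $d$, with $k$-rational critical points. After moving them to $0$ and $\infty$, we have $f(z)=M(z^d)$ for some $M\in\mathrm{PGL}_2(k)$. Let $T\subset\Berk$ be the tree spanned by $\PP^1(k)$. It consists of $\infty$ and the points $\zeta(a,t)$ with $a\in k$ and $t\ge0$. At each of its points, at most $q+1$ directions meet $T$.

\begin{lemma}\label{lem:injective}
The map $f$ sends $T$ injectively into $T$.
\end{lemma}
\begin{proof}
It is enough to treat $z\mapsto z^\ell$ for a prime $\ell$ dividing $d$. This map preserves $T$, and its fibers in $\Berk$ are the orbits of the $\ell$-th roots of unity. Suppose that such a root $\omega$ carries $\zeta(a,t)$ to a different point $\zeta(b,t)$, where $a,b\in k$. Then $|b-\omega a|\le t<|a-\omega a|$, so $|b/a-\omega|<|1-\omega|$. Any two distinct $\ell$-th roots of unity are at distance $|1-\omega|$. By Krasner's lemma $\omega\in k$, a contradiction.
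\end{proof}

Fix a cycle of $f$ in $\PP^1(k)$, of length $n\ge3$. Let $T'\subset T$ be the tree that it spans, and let the \emph{core} $Z\subset\HH$ be the tree spanned by the branch points of $T'$.

\begin{lemma}\label{lem:core}
The map $f$ restricts to a homeomorphism of $T'$ and to an isometry of $Z$. There is at most one point $w\in Z$ with $\deg_wf>1$, and such a point has type II.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:injective}, $f$ maps each segment $[a,b]\subset T$ homeomorphically onto $[f(a),f(b)]$. So it restricts to homeomorphisms of $T'$ and of $Z$. The core has finite total length. By \ref{B:map}, $f$ must therefore be an isometry of $Z$, with local degree $1$ at all but finitely many of its points.

The local degree of $f$ at a point is the number of $d$-th roots of unity that fix it. So the ramified points form the connected set
\begin{equation}\label{eq:tube}
\{\infty\}\cup\{\zeta(a,t):t\ge\theta|a|\},\qquad\text{where }\theta=\min\{|1-\omega|:\omega^d=1,\ \omega\ne1\}.
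\end{equation}
Its intersection with $Z$ is connected and finite, so has at most one point $w$. If $w$ had type III, then both directions at $w$ would meet $Z$, and $Z$ would share a nontrivial segment with \eqref{eq:tube}.
\end{proof}

\begin{lemma}\label{lem:period}
The prime-to-$p$ part of $n$ is at most $(q+1)^3$. If $k=\QQ_2$, then the odd part of $n$ divides $3$. If $k=\QQ_3$, then $16$ does not divide $n$.
\end{lemma}
\begin{proof}
The isometry $f|_Z$ has finite order and fixes the center $y_0$ of $Z$, which has type II. Mark $y_0$, the branch points of $T'$, and the orbit of $w$ if $w$ exists. Then $f$ permutes the marked points. Let $y_0,\ldots,y_s$ be the marked points, in order, on the segment from $y_0$ to a point $y_{s+1}$ of the cycle. Let $n_i$ be the period of $y_i$.

For $0\le i\le s$, let $\tau_i$ be the map $(f^{n_i})_*$ on directions at $y_i$, and let $U_i$ be the direction containing $y_{i+1}$. The period of $U_i$ under $\tau_i$ is $m_i=n_{i+1}/n_i$. For $i\ge1$, the map $\tau_i$ also fixes the direction containing $y_0$. Thus
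\begin{equation}\label{eq:factors}
n=m_0m_1\cdots m_s,\qquad m_0\le q+1,\qquad m_i\le q\ \text{ for }i\ge1.
\end{equation}
This proves the assertion for $\QQ_2$. The points $y_0,\ldots,y_s$ are at different distances from $y_0$, so at most one of them, say $y_{i_*}$, is in the orbit of $w$. If there is none, put $i_*=s+1$. For $i\ne i_*$, the map $\tau_i$ is a M\"obius transformation.

Call $i$ \emph{neutral} if the cycle of $U_i$ under $\tau_i$ has multiplier $1$. We claim that if $i<s$ is neutral, then $\tau_{i+1}$ has multiplier $1$ at the direction containing $y_0$. The map $\psi=f^{n_{i+1}}$ fixes $[y_i,y_{i+1}]$ pointwise, and has local degree $1$ on its interior. Choose a coordinate in which this segment lies in $[0,\infty]$, and put $u(z)=\psi(z)/z$. At an interior point of type II, $\psi_*$ is a M\"obius transformation fixing $0$ and $\infty$, so the reduction of $u$ there is a nonzero constant. Hence $u$ sends no interior point to $\zeta(0,1)$. By connectedness, it sends the whole open segment into a single residue class $\alpha\ne0,\infty$. At either endpoint, the reduction of $u$ therefore takes the value $\alpha$ at the direction along the segment. So the multipliers of $\psi_*$ at these two directions are $\alpha$ and $\alpha^{-1}$, which proves the claim. We now observe:
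\begin{itemize}
\item If $i\ne i_*$ and $m_i>1$, then $\tau_i^{m_i}$ has at least three fixed points and is the identity. So $i$ is neutral.
\item If $i<s$ is neutral and $i+1\ne i_*$, then $\tau_{i+1}$ is conjugate to a translation, possibly trivial. So $m_{i+1}\in\{1,p\}$, and $i+1$ is neutral.
\end{itemize}
It follows that at most one index $i<i_*$, and at most one index $i>i_*$, has $m_i\notin\{1,p\}$. With \eqref{eq:factors}, this gives the bound $(q+1)^3$.

Finally, let $k=\QQ_3$ and suppose that $16$ divides $n$. Here $m_0\le4$, and $m_i\le3$ for $i\ge1$. So three of the factors are even, which forces $0<i_*<s$ and $m_{i_*}=2$. Then three directions at $y_{i_*}$ meet $Z$, and the same is true at $w$. In particular, $w$ is a $k$-vertex. Since $-\log\theta\le1/2$ in \eqref{eq:tube}, it lies on $[0,\infty]$. Four directions at $w$ meet $T$, and two of them run along $[0,\infty]$, where $f$ is ramified. By Lemma \ref{lem:core} these two miss $Z$, a contradiction.
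\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
(1) The only roots of unity in $\QQ_2$ and $\QQ_3$ are $\pm1$, so the lemmas above apply to both fields. Since $f$ is injective on $\PP^1(\QQ)$, every rational preperiodic point is periodic. By Lemma \ref{lem:period}, its period divides $24$.

To count these points, note that $f^{24}$ is a homeomorphism of $\PP^1(\RR)$ with at most $48$ real critical points. Elsewhere it has negative Schwarzian derivative, because $z^d$ does. A diffeomorphism of intervals with negative Schwarzian derivative changes the cross-ratio of any four distinct points \cite[\S IV.1]{dMvS}. So $f^{24}$ has at most three fixed points on each open arc between consecutive critical points. In total, it has at most $4\cdot48=192$ real fixed points.

For $n\ge3$, a point of $\Per_{d,n}(\QQ)$ is represented by a unique normalized map with $0$ as its marked critical point. This map is defined over $\QQ$, so its other critical point is rational as well. Hence $n$ divides $24$.

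(2) The critical points of $f$ are defined over an extension $L$ of $K$ with $[L:\QQ]\le2D$. By Dirichlet's theorem, there are two distinct primes $p$ and $p'$, depending only on $d$, that are primitive roots modulo every prime factor $\ell$ of $d$. A primitive $\ell$-th root of unity has degree $\ell-1>2D$ over $\QQ_p$ and over $\QQ_{p'}$. So the lemmas apply to the completions of $L$ above $p$ and above $p'$. Every preperiodic point in $\PP^1(L)$ is therefore periodic, of period at most $(p^{2D}+1)^3(p'^{\,2D}+1)^3$. Since $f$ has at most $d^n+1$ points of period $n$, the theorem follows.
\end{proof}

\begin{thebibliography}{BIJL14}

\bibitem[Bak06]{Baker} M.~Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem[BR10]{BR} M.~Baker and R.~Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.

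\bibitem[Ben19]{Benedetto} R.~L. Benedetto, \emph{Dynamics in one non-archimedean variable}, Grad. Stud. Math. 198, Amer. Math. Soc., 2019.

\bibitem[BIJL14]{BIJL} R.~Benedetto, P.~Ingram, R.~Jones and A.~Levy, \emph{Attracting cycles in $p$-adic dynamics and height bounds for postcritically finite maps}, Duke Math. J. \textbf{163} (2014), 2325--2356.

\bibitem[dMvS93]{dMvS} W.~de Melo and S.~van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem[FG24]{FG} C.~Favre and C.~Gong, \emph{Non-Archimedean techniques and dynamical degenerations}, preprint, 2024.

\bibitem[FRL06]{FRL} C.~Favre and J.~Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

\bibitem[Fre89]{Frey} G.~Frey, \emph{Links between solutions of $A-B=C$ and elliptic curves}, in: Number theory (Ulm, 1987), Lecture Notes in Math. 1380, Springer, 1989, 31--62.

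\bibitem[HS88]{HS} M.~Hindry and J.~H. Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. \textbf{93} (1988), 419--450.

\bibitem[Ing18]{Ingram} P.~Ingram, \emph{The critical height is a moduli height}, Duke Math. J. \textbf{167} (2018), 1311--1346.

\bibitem[JX26]{JX} Z.~Ji and J.~Xie, \emph{Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation}, arXiv:2607.12561.

\bibitem[Kiw06]{Kiwi} J.~Kiwi, \emph{Puiseux series polynomial dynamics and iteration of complex cubic polynomials}, Ann. Inst. Fourier \textbf{56} (2006), 1337--1404.

\bibitem[Loo21a]{Looper1} N.~R. Looper, \emph{Dynamical uniform boundedness and the $abc$-conjecture}, Invent. Math. \textbf{225} (2021), 1--44.

\bibitem[Loo21b]{Looper2} N.~R. Looper, \emph{The uniform boundedness and dynamical Lang conjectures for polynomials}, preprint, 2021.

\bibitem[Loo21c]{Looper3} N.~R. Looper, \emph{A Bogomolov property for the canonical height of maps with superattracting periodic points}, arXiv:2106.13003.

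\bibitem[Luo21]{Luo} Y.~Luo, \emph{Limits of rational maps, $\mathbb{R}$-trees and barycentric extension}, Adv. Math. \textbf{393} (2021).

\bibitem[Mil93]{Milnor} J.~Milnor, \emph{Geometry and dynamics of quadratic rational maps}, Experiment. Math. \textbf{2} (1993), 37--83.

\bibitem[MS94]{MS} P.~Morton and J.~H. Silverman, \emph{Rational periodic points of rational functions}, Internat. Math. Res. Notices (1994), no.~2, 97--110.

\bibitem[Pas26]{Pasten} H.~Pasten, \emph{A bound related to the $abc$ conjecture}, arXiv:2612.02284.

\bibitem[Ram22]{Ramadas} R.~Ramadas, \emph{Moduli spaces of quadratic maps: arithmetic and geometry}, arXiv:2205.07349.

\bibitem[RS20]{RS} R.~Ramadas and R.~Silversmith, \emph{Equations at infinity for critical-orbit-relation families of rational maps}, arXiv:2008.10095.

\bibitem[Sil07]{Silverman} J.~H. Silverman, \emph{The arithmetic of dynamical systems}, Grad. Texts in Math. 241, Springer, 2007.

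\bibitem[Tru09]{Trucco} E.~Trucco, \emph{Wandering Fatou components and algebraic Julia sets}, arXiv:0909.4528.

\bibitem[Zha26]{Zhang} R.~Zhang, \emph{Dynamical uniform boundedness for unicritical polynomials}, arXiv:2609.13431.

\end{thebibliography}
\end{document}
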